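\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\def\Q{\mathbb Q}\def\E{\mathbb E}\def\X{\mathbb X}
\def\sF{\mathscr F}\def\sD{\mathscr D}
\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\av#1{\left\langle #1\right\rangle}
\def\leg#1#2{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title[Mollified Moments of Even Order Twists]{Mollified Moments of Even Order Twists of $L$-Functions of Degree Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
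\keywords{Non-vanishing, mollified moments, quadratic twists, automorphic $L$-functions.}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL(3)$ over $\Q$, not assumed to be self-dual or tempered. We show under the generalized Riemann Hypothesis (GRH) that $L(1/2,\pi\otimes\chi)\neq0$ for a positive proportion of the quadratic Dirichlet characters $\chi$, and more generally of the characters of any fixed even order. The same holds for $\GL(2)$ when the order is at least four or $\pi$ is not self-dual. The proof compares a mollified first moment with an upper bound for the mollified second moment, both uniform in an auxiliary twist of polynomially large conductor.
\end{abstract}

\maketitle

\section{Introduction}

D. Goldfeld conjectured in \cite{Gol} that the quadratic twists of an elliptic curve over $\Q$ have average analytic rank $1/2$, and a proof has recently been announced in \cite{OAI}. For a general cuspidal automorphic representation $\pi$ of $\GL(m)$ over $\Q$, one expects that $L(1/2,\pi\otimes\chi)\ne0$ for almost all quadratic characters $\chi$, apart from the zeros forced by the root number. Even a positive proportion is known in few cases. By studying low-lying zeros under GRH, \"Ozl\"uk and Snyder \cite{OS} obtained the proportion $15/16$ for quadratic Dirichlet $L$-functions, and Heath-Brown \cite{HB} obtained $1/4$ for the even twists of an elliptic curve. Soundararajan \cite{Sound00} obtained $7/8$ in the first family unconditionally, from two mollified moments.

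For $m=2$, Friedberg and Hoffstein \cite{FH} found infinitely many non-vanishing quadratic twists whenever the root number allows it. For $m=3$, the first moment was studied through multiple Dirichlet series by Bump, Friedberg and Hoffstein \cite{BFH}, and later in \cite{CD,HK,KL}. The work closest to ours is that of Hua and Huang \cite{HH}. They computed the twisted first moment for every Hecke--Maass cusp form for $\SL(3,\mathbb Z)$, and noted that it yields $X^{1/2-\eps}$ non-vanishing twists of conductor up to $X$. Under GRH the first moment can be compared with a nearly sharp bound for the second, but this still loses a power of $\log X$.

In this paper we obtain a positive proportion, under GRH, for every cuspidal $\pi$ on $\GL(3)$. The main new case is that of a representation which is not self-dual, where neither of the usual methods applies. The second moment has degree six and is far out of reach. The family has unitary symmetry, so that low-lying zeros give non-vanishing only from Fourier support beyond $(-1,1)$, whereas the method of \cite{HB,OS} stops at $(-2/m,2/m)$. Twists of higher order also form unitary families, even when $\pi$ comes from an elliptic curve. In that case Kriz and Nordentoft \cite{KN} have proved unconditional lower bounds of the shape $X/(\log X)^{1-\alpha}$ for many orders. We treat all even orders at once.

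Throughout, GRH is the statement that $L(s,\xi)$, $L(s,\pi\otimes\xi)$ and $L(s,\pi\times(\pi\otimes\xi))$ have no zeros with $\re s>1/2$, for every Dirichlet character $\xi$. Let $\sF_n(X)$ be the set of primitive Dirichlet characters of order $n$ and conductor at most $X$.

\begin{thm}\label{thm:main}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(m)$ over $\Q$, where $m\in\{2,3\}$, and let $n\ge2$ be even. If $m=n=2$, suppose that $\pi$ is not self-dual. Then, assuming GRH,
\[
\liminf_{X\to\infty}\frac{\#\{\chi\in\sF_n(X): L(1/2,\pi\otimes\chi)\neq0\}}{\#\sF_n(X)}>0 .
\]
\end{thm}

The Ramanujan conjecture is not assumed. Since $\pi$ may be replaced by $\pi\otimes|\cdot|^{it}$, the theorem applies to every point of the critical line. For an elliptic curve $E/\Q$ and any even $n\ge4$, it gives $L(E,1,\chi)\ne0$ for a positive proportion of the characters of order $n$. For $n=2$ only the hypothesis on $L(s,\pi\otimes\xi)$ is needed (Remark \ref{rem:hyp}). The proportion is very small and we do not compute it. We prove nothing for odd $n$ or for $m\ge4$.

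\subsection{Statement of Results}
Let $N$ be the conductor of $\pi$. Let $Q$ be a multiple of $8N$, let $\psi$ be a primitive Dirichlet character of conductor dividing $Q$, and let $a\equiv1\bmod4$ be coprime to $Q$. We put
\begin{equation}\label{family}
\Pi=\pi\otimes\psi,\qquad \sD=\{d>1: d\text{ square-free},\ d\equiv a\bmod Q\},
\end{equation}
and write $\chi_d=(\frac d\cdot)$. If $\Pi$ is self-dual, then the root number of $\Pi\otimes\chi_d$ is constant on $\sD$ (see section \ref{sec:L}). We call $(Q,\psi,a)$ \emph{admissible} unless $\Pi$ is self-dual and this constant is $-1$. Theorem \ref{thm:main} is deduced from the following uniform statement.

\begin{thm}\label{thm:uniform}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(2)$ or $\GL(3)$ over $\Q$, and assume GRH. There are $c,\delta,X_0>0$, depending only on $\pi$, such that
\[
\#\{d\in\sD: d\le X,\ L(1/2,\Pi\otimes\chi_d)\ne0\}\ge cX/Q
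\]
for all $X\ge X_0$ and all admissible $(Q,\psi,a)$ with $Q\le X^\delta$.
\end{thm}

This rests on two moment estimates. In them $L_d(s)$ is $L(s,\Pi\otimes\chi_d)$ without its Euler factors at $p\mid Q$, and $\av\cdot$ is the smooth average over $d\in\sD\cap[X/2,X]$ defined in \eqref{average}. The mollifier $M(d)$ is defined in section \ref{sec:mollifier} and involves the primes up to $X^\theta$. In both theorems $\theta>0$ is sufficiently small in terms of $\pi$, the number $X$ is sufficiently large in terms of $\pi$ and $\theta$, and $Q\le X^{\theta^3}$.

\begin{thm}\label{thm:upper}
Assuming GRH, we have $\av{|L_d(1/2)M(d)|^2}\ll_{\pi,\theta}1$.
\end{thm}

\begin{thm}\label{thm:first}
Assuming GRH, we have $|\av{L_d(1/2)M(d)}|\gg_\pi1$ for every admissible $(Q,\psi,a)$.
\end{thm}

Theorem \ref{thm:upper} is proved in section \ref{sec:upper} by the method of Soundararajan \cite{Sound09} and Harper \cite{Har}. Mollifiers built from truncated exponentials go back to Radziwi{\l}{\l} and Soundararajan \cite{RS} and to Lester and Radziwi{\l}{\l} \cite{LR}. David, Florea and Lal\'in \cite{DFL} paired such an upper bound with a first moment to prove non-vanishing for cubic characters over function fields, and G\"ulo\u glu and Yesilyurt \cite{GY} did so over the Eisenstein field.

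Theorem \ref{thm:first} is proved in section \ref{sec:first}, starting from Poisson summation as in \cite{HH,Sound00}. Our mollifier inverts the complete local factors. This makes the main term an expectation that is close to $1$, whatever the Satake parameters are. The dual sum has a main term of its own, which could cancel the first. When $\Pi$ is not self-dual, we show that the mollifier makes it small, uniformly in $\psi$.

\section{Preliminary}

\subsection{Notation}
The letters $c,C$ denote positive constants which may change from line to line. They, and all implied constants, depend only on $\pi$ and on $\eps$ where it occurs, unless we say otherwise. In particular they do not depend on $Q$, $\psi$, $a$ or $\theta$. We write $e(x)=e^{2\pi ix}$ and $\widehat W(t)=\int W(x)e(-tx)\,dx$, and $\|W\|_*$ is the largest supremum norm of $W$ and its first five derivatives. Sums and products over primes omit the primes dividing $Q$ unless these are indicated. We assume GRH from now on.

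\subsection{The $L$-functions}\label{sec:L}
For $p\nmid Q$, let $\alpha_1(p),\dots,\alpha_m(p)$ be the Satake parameters of $\Pi$, and put $A_p=\max_j|\alpha_j(p)|\ge1$. For $x\in\{0,\pm1\}$ we write
\[
L_p(u,x)=\prod_{j=1}^m\Bigl(1-\frac{x\,\alpha_j(p)}{p^{1/2+u}}\Bigr)^{-1}
=\sum_{k\ge0}\frac{\lambda(p^k)x^k}{p^{k(1/2+u)}} .
\]
We extend $\lambda$ to a multiplicative function supported on the integers coprime to $Q$. Thus $L_d(s)=\sum_n\lambda(n)\chi_d(n)n^{-s}$. By \cite{LRS,MS},
\begin{equation}\label{LRS}
A_p\le p^{2/5},\qquad |\lambda(p^k)|\le(k+1)^2A_p^k .
\end{equation}
The bound $p^{2/5}$ also holds for the local parameters at ramified primes. The gamma factor $\gamma(s)$ of $\Pi$, which depends only on $\pi$ and the parity of $\psi$, has no poles in $\re s>2/5$.

The multisets $\{\overline{\alpha_j(p)}\}$ and $\{\alpha_j(p)^{-1}\}$ agree. As $m\le3$, at most one parameter lies outside the unit circle, and so $A_p\le|\lambda(p)|+2$. The function $-L'/L(s,\pi\times\tilde\pi)$ has non-negative coefficients and a simple pole at $1$. Evaluating it at $1+1/\log x$ gives
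\begin{equation}\label{mertens}
\sum_{p\le x}\frac{A_p^2\log p}{p}\ll\log x\qquad(x\ge2).
\end{equation}
It follows that
\begin{equation}\label{mertens2}
\sum_{x<p\le x^3}\frac{A_p^2}{p}\ll1,\qquad
\sum_{p>x}\frac{A_p^2}{p^{1+1/\log x}}\ll1,\qquad
\sum_p\frac{A_p^2}{p^{1+\eps}}\ll1 .
\end{equation}

The conductor $q$ of $\Pi$ is at most $NQ^m$ by \cite{BH}, and its prime factors divide $Q$. For $p\mid Q$ the value $\chi_d(p)$ is constant on $\sD$. Hence
\[
g(s)=q^{s/2}\gamma(s)\prod_{p\mid Q}L_p(s,\Pi\otimes\chi_d)
\]
does not depend on $d\in\sD$. The function $\Lambda_d(s)=d^{ms/2}g(s)L_d(s)$ is entire and satisfies
\begin{equation}\label{FE}
\Lambda_d(s)=\epsilon_d\,\overline{\Lambda_d(1-\bar s)},\qquad
\epsilon_d=\epsilon(\Pi)\chi_d(q)\prod_{p\mid d}\alpha_1(p)\cdots\alpha_m(p).
\end{equation}
Here $\alpha_1(p)\cdots\alpha_m(p)=\omega(p)\psi(p)^mp^{i\tau}$, where the character $\omega$ modulo $N$ and the real number $\tau$ are given by the central character of $\pi$. Therefore $\epsilon_d=\epsilon_0d^{i\tau}$ with $\epsilon_0$ constant on $\sD$. If $\Pi$ is self-dual, then $\tau=0$ and $\epsilon_0=\pm1$.

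Littlewood's deduction of the Lindel\"of Hypothesis from the Riemann Hypothesis \cite[\S14.2]{Tit} uses only a polynomial bound and the Euler product in $\re s\ge2$. Together with \eqref{LRS}, it shows that for every character $\xi$ modulo a multiple $k$ of $Q$, primitive or not,
\begin{equation}\label{lindelof}
\sum_n\frac{\lambda(n)\xi(n)}{n^s}\ll\bigl(k(1+|s|)\bigr)^\eps\qquad(\re s\ge1/2+\eps).
\end{equation}
The left side is understood by analytic continuation. It is entire because $\pi$ is cuspidal and $m\ge2$.

\subsection{The Symmetric Square}
Put
\[
D(s)=\prod_pD_p(s),\qquad D_p(s)=\prod_{i\le j}\bigl(1-\alpha_i(p)\alpha_j(p)p^{-s}\bigr)^{-1},\qquad s_0=1+\frac{2i\tau}m .
\]

\begin{lem}\label{lem:sym}
\textup{(i)} The function $(s-s_0)D(s)$ is holomorphic and $\ll(Q(1+|s|))^C$ for $\re s\ge9/10$. There is $r\in\{0,1\}$, with $r=0$ unless $\Pi$ is self-dual, such that
\[
\frac{D'}{D}(s)=-\frac r{s-1}+O(\log Q)\qquad(|s-1|\le c).
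\]
\textup{(ii)} If $\Pi$ is not self-dual and $\max(Q,C)\le z\le y$, then
\[
\sum_{z<p\le y}\frac{(\im\lambda(p))^2}{p}=\frac12\log\frac{\log y}{\log z}+O(1).
\]
\end{lem}

\begin{proof}
We have $D=R_1/R_2$, where $R_1(s)$ is $L(s,\Pi\times\Pi)$ and $R_2(s)$ is the exterior square $L$-function, both without their factors at $p\mid Q$. If $\omega_\Pi$ is the central character, the exterior square is $\omega_\Pi$ for $m=2$ and $\tilde\Pi\otimes\omega_\Pi$ for $m=3$. By GRH and the bounds for the local parameters, neither $R_1$ nor $R_2$ vanishes for $\re s>4/5$.

A pole of $R_1$ in this region is simple and lies at a point $1+it$ with $\Pi\otimes|\cdot|^{it}\cong\tilde\Pi$. Comparing central characters shows that this point is $s_0$. The function $R_2$ can have a pole only if $m=2$, and then $\tilde\Pi\cong\Pi\otimes\omega_\Pi^{-1}$ shows that $R_1$ has a pole at the same point.

Multiply $R_j$ by $(s-s_0)/s$ if it has a pole. The result is holomorphic, zero-free and $\ll(Q(1+|s|))^C$ for $\re s\ge5/6$. By the Borel--Carath\'eodory theorem, its logarithm and its logarithmic derivative are $O(\log Q(1+|s|))$ for $\re s\ge9/10$. This proves (i). It also shows that $R_1'/R_1\ll\log Q$ for $|s-1|\le c$ when $\Pi$ is not self-dual.

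By \eqref{LRS}--\eqref{mertens2},
\[
\log R_1\Bigl(1+\frac1{\log x}\Bigr)=\sum_{p\le x}\frac{\lambda(p)^2}p+O(1).
\]
Taking $x=y$ and $x=z$, we find in the situation of (ii) that
\[
\sum_{z<p\le y}\frac{\lambda(p)^2}p\ll1+\frac{\log Q}{\log z}\ll1 .
\]
The same argument for the fixed function $L(s,\pi\times\tilde\pi)$ gives $\sum_{z<p\le y}|\lambda(p)|^2/p=\log(\log y/\log z)+O(1)$. Now use $2(\im\lambda)^2=|\lambda|^2-\re\lambda^2$.
\end{proof}

\begin{rem}\label{rem:hyp}
This lemma is the only place where GRH is used for functions other than $L(s,\pi\otimes\xi)$. For fixed $Q$ and $\psi$ the extra hypothesis can be dropped. The estimates near $s=1$ then follow from non-vanishing on $\re s=1$ \cite{Sha}. The continuation of $D$ follows from GRH for the twists of $\pi$ if $m=3$, and from \cite{GJ} if $m=2$.
\end{rem}

\subsection{Quadratic Gauss Sums}
For odd $k\ge1$, let $\iota_k=1$ or $i$ according as $k\equiv1$ or $3\bmod4$, and put
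\[
G_h(k)=\overline{\iota_k}\sum_{x\bmod k}\leg xk e\Bigl(\frac{hx}k\Bigr).
\]

\begin{lem}[{\cite[Lemma 2.3]{Sound00}}]\label{lem:gauss}
The function $G_h(k)$ is multiplicative in $k$. If $p^\nu\,\|\,h$, with $\nu=\infty$ for $h=0$, and if $\beta\ge1$, then
\[
G_h(p^\beta)=\begin{cases}
\varphi(p^\beta)&\text{if $\beta\le\nu$ is even,}\\
-p^\nu&\text{if $\beta=\nu+1$ is even,}\\
\bigl(\frac{hp^{-\nu}}p\bigr)p^{\nu+1/2}&\text{if $\beta=\nu+1$ is odd,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{lem}

\subsection{Averages over the Family}
For a smooth function $W$ supported in $[1/2,1]$, put
\begin{equation}\label{average}
\av{F(d)}_W=\frac1{\varrho X}\sum_{d\in\sD}F(d)W\Bigl(\frac dX\Bigr),\qquad
\varrho=\frac1Q\prod_p\Bigl(1-\frac1{p^2}\Bigr)\asymp\frac1Q .
\end{equation}
We fix such a function $W_0\ge0$ with $\widehat W_0(0)=1$, and write $\av\cdot$ for $\av\cdot_{W_0}$.

For $p\nmid Q$, let $\X(p)$ be independent random variables, equal to $0$ with probability $1/(p+1)$ and to each of $\pm1$ with probability $p/(2p+2)$. Extend $\X$ completely multiplicatively to the integers $l$ coprime to $Q$. Then $\E\,\X(l)$ is $\prod_{p\mid l}p/(p+1)$ if $l$ is a square, and is $0$ otherwise.

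By a \emph{polynomial} we mean a finite formal sum $F=\sum_lf(l)\X(l)$. We put
\[
F(d)=\sum_lf(l)\chi_d(l),\qquad \|F\|=\sum_l|f(l)|\,l^2 .
\]
Note that $\|\overline F\|=\|F\|$ and $\|F_1F_2\|\le\|F_1\|\,\|F_2\|$.

\begin{lem}\label{lem:model}
For every polynomial $F$ we have $\av{F(d)}=\E F+O(Q\|F\|X^{-1/2})$.
\end{lem}

\begin{proof}
It suffices to treat $F=\X(l)$. We insert $\mu^2(d)=\sum_{b^2\mid d}\mu(b)$ and split $d/b^2$ into classes modulo $Ql$. This gives
\[
\varrho X\av{\chi_d(l)}=\sum_{\substack{b\le\sqrt X\\(b,Ql)=1}}\mu(b)
\Bigl(\mathbf 1_{l=\square}\frac{\varphi(l)}l\frac X{b^2Q}+O(l)\Bigr)
=\varrho X\,\E\,\X(l)+O(l\sqrt X).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:subgauss}
Let $S=\sum_p(b_p\X(p)+c_p\X(p)^2)$ be a finite sum with $\sum_p(|b_p|^2+|c_p|)\ll1$. Then $\E\,e^{4|S|}\ll1$, and $\E|S|^k\le(Ck)^{k/2}$ for all integers $k\ge1$.
\end{lem}

\begin{proof}
The terms involving $c_p$ contribute $O(1)$ to $S$. For real $t$ we have $\E\,e^{t\X(p)}\le e^{t^2/2}$. Separating real and imaginary parts, we get $\E\,e^{t|S|}\le e^{Ct^2}$ for $t\ge1$. The second claim follows on taking $t=\sqrt k$ in $|S|^k\le k!\,t^{-k}e^{t|S|}$.
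\end{proof}

\section{Definition of the Mollifier}

We first need the inequality of Soundararajan \cite{Sound09}, extended to general $L$-functions by Chandee \cite{Cha}. We include a proof because $\pi$ need not be tempered. For $x\ge3$, put
\[
w_x(n)=n^{-1/\log x}\max\Bigl(0,1-\frac{\log n}{\log x}\Bigr),\qquad
T_x=\sum_{p\le x}\bigl(1-w_x(p)\bigr)\frac{\lambda(p)\X(p)}{\sqrt p}.
\]
For every $n\ge1$ we have
\begin{equation}\label{weight}
0\le1-w_x(n)\le\frac{2\log n}{\log x}.
\end{equation}

\begin{lem}\label{lem:logL}
If $d\in\sD$, $x\ge3$ and $d,x,Q\le X$, then
\[
|L_d(1/2)|\le\exp\Bigl(|T_x(d)|+C\frac{\log X}{\log x}\Bigr)\prod_{p\le x}|L_p(0,\chi_d(p))| .
\]
\end{lem}

\begin{proof}
Let $L(s)=L(s,\Pi\otimes\chi_d)$, with all its finite Euler factors, and write $\log L(s)=\sum_n\beta(n)n^{-s}$. We may assume that $L(1/2)\neq0$. For $1/2<\sigma\le2$, the Hadamard product gives
\begin{equation}\label{hadamard}
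\re\frac{L'}L(\sigma)=Z(\sigma)+O(\log X),\qquad
Z(\sigma)=\sum_\rho\frac{\sigma-1/2}{|\sigma-\rho|^2}\ge0,
\end{equation}
where $\rho$ runs over the non-trivial zeros. Put $\eta=1/\log x$ and $\sigma_0=1/2+\eta$. Then \eqref{hadamard} implies $\log|L(1/2)|\le\log|L(\sigma_0)|+O(\eta\log X)$.

Move the contour to the left in $\frac1{2\pi i}\int_{(2)}\frac{L'}L(\sigma+v)x^vv^{-2}\,dv$, and integrate the resulting identity over $\sigma\ge\sigma_0$. We obtain
\[
\log L(\sigma_0)=\sum_n\frac{\beta(n)w_x(n)}{\sqrt n}-\eta\frac{L'}L(\sigma_0)
+\eta\sum_\rho\int_{\sigma_0}^\infty\frac{x^{\rho-\sigma}}{(\rho-\sigma)^2}\,d\sigma,
\]
where now the trivial zeros are included. These have real part at most $2/5$ and contribute $O(1)$. The non-trivial zeros contribute at most $\eta Z(\sigma_0)/e$ in absolute value. By \eqref{hadamard}, the middle term has real part $-\eta Z(\sigma_0)+O(\eta\log X)$. Hence
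\[
\log|L(1/2)|\le\re\sum_n\frac{\beta(n)w_x(n)}{\sqrt n}+O(\eta\log X).
\]

We now replace $w_x(p^k)$ by $1$ for all $k\ge1$, whenever $p\le x$ or $p\mid Q$. By \eqref{LRS} and \eqref{weight}, the primes dividing $Q$ change the sum by $O(\eta\log Q)$. For the other primes, the terms with $k\ge2$ change it by $O(\eta\sum_{p\le x}A_p^2p^{-1}\log p)=O(1)$, and the terms with $k=1$ change it by $T_x(d)$. Cancelling the Euler factors at $p\mid Q$ from both sides gives the lemma.
\end{proof}

\subsection{The Mollifier}\label{sec:mollifier}
Let $y=X^\theta$, and let $J$ be the least integer with $y^{e^{-J}}\le(\log X)^{1/2}$. For $0\le j\le J$, put
\[
\theta_j=\theta e^{j-J},\qquad x_j=X^{\theta_j},\qquad \ell_j=\bigl\lceil10\,\theta_j^{-3/4}\bigr\rceil .
\]
Thus $x_J=y$ and $(\log X)^{1/6}\le x_0\le(\log X)^{1/2}$. Let $\cI_0=(1,x_0]$, and let $\cI_j=(x_{j-1},x_j]$ for $j\ge1$.

For $x\in\{0,\pm1\}$ we can write
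\[
\log L_p(u,x)=b_p(u)x+c_p(u)x^2,
\]
where $b_p$ and $c_p$ collect the odd and the even terms of the logarithmic series. For $p\le y$ and $|u|\le1/\log X$, the bound \eqref{LRS} gives
\begin{equation}\label{bc}
b_p(u)\ll\frac{A_p}{\sqrt p},\quad c_p(u)\ll\frac{A_p^2}p,\quad
b_p'(u)\ll\frac{A_p\log p}{\sqrt p},\quad c_p'(u)\ll\frac{A_p^2\log p}p .
\end{equation}
Put
\[
P_j(u)=\sum_{p\in\cI_j}\bigl(b_p(u)\X(p)+c_p(u)\X(p)^2\bigr),\qquad P_j=P_j(0).
\]
By \eqref{mertens}, \eqref{mertens2} and \eqref{weight}, Lemma \ref{lem:subgauss} applies to $P_j(u)$ and to $T_{x_j}$ for all $j\ge1$.

\begin{defn}
Let $E_\ell(z)=\sum_{0\le k\le\ell}z^k/k!$. The mollifier is the polynomial $M=M_0M_1\cdots M_J$, where
\[
M_0=\prod_{p\le x_0}L_p(0,\X(p))^{-1},\qquad M_j=E_{\ell_j}(-P_j)\quad(1\le j\le J).
\]
\end{defn}

For large $X$ we have
\begin{equation}\label{lengthP}
\|P_j\|\le x_j^6,\qquad\|T_{x_j}\|\le x_j^6 .
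\end{equation}
Hence $1\le\|M_j\|\le e\,x_j^{6\ell_j}$ for $j\ge1$, while $1\le\|M_0\|\le e^{Cx_0}$. Since $\sum_j\theta_j\ell_j\ll\theta^{1/4}$ and $e^J\le\log X$, it follows for small $\theta$ that
\begin{equation}\label{lengthM}
\prod_{j=0}^J\|M_j\|\le X^{1/100}.
\end{equation}

\section{Upper Bound for the Second Mollified Moment}\label{sec:upper}

For $1\le j\le J$, let $\cB_j$ be the set of $d\in\sD$ at which at least one of the polynomials $P_j$ and $T_{x_j}$ exceeds $\theta_j^{-3/4}$ in absolute value.

\begin{lem}\label{lem:bad}
We have $\av{\mathbf 1_{\cB_j}(d)}\ll\exp\bigl(-c\,\theta_j^{-1}\log\theta_j^{-1}\bigr)$.
\end{lem}

\begin{proof}
Let $S$ be $P_j$ or $T_{x_j}$, and let $k=\lfloor1/(48\theta_j)\rfloor$. Then $\|S\|^{2k}\le X^{1/4}$ by \eqref{lengthP}. Lemmas \ref{lem:model} and \ref{lem:subgauss} give $\av{|S(d)|^{2k}}\ll(Ck)^k$. The average in question is therefore $\ll(Ck\theta_j^{3/2})^k\le(C\theta_j^{1/2})^k$.
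\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
If $|z|\le\ell/10$, then
\[
|e^zE_\ell(-z)-1|\le e^{\ell/10}\sum_{k>\ell}(e/10)^k\le e^{-\ell}.
\]
Suppose that $0\le j\le J$, and that $d\le X$ lies in none of $\cB_1,\dots,\cB_j$. Since $\sum_ie^{-\ell_i}\ll1$, the last inequality shows that
\[
|M_0(d)\cdots M_j(d)|\prod_{p\le x_j}|L_p(0,\chi_d(p))|\ll1 .
\]
Moreover $T_{x_j}(d)\ll1/\theta_j$. For $j\ge1$ this holds because $d\notin\cB_j$, and for $j=0$ because $T_{x_0}(d)\ll x_0\le1/\theta_0$. Lemma \ref{lem:logL} with $x=x_j$ now gives
\begin{equation}\label{pointwise}
|L_d(1/2)M_0(d)\cdots M_j(d)|\le e^{C/\theta_j}.
\end{equation}

In particular, the $d$ lying in no $\cB_i$ contribute $O(e^{C/\theta})$ to the second moment. Any other $d$ has a least index $j+1$ with $d\in\cB_{j+1}$. By \eqref{lengthM}, Lemma \ref{lem:model}, independence and the inequality $|M_i|\le e^{|P_i|}$,
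\[
\av{|M_{j+1}(d)\cdots M_J(d)|^4}=\prod_{j<i\le J}\E|M_i|^4+O(1)\ll C^{J-j}.
\]
By \eqref{pointwise}, the Cauchy--Schwarz inequality and Lemma \ref{lem:bad}, these $d$ contribute
\[
\ll\sum_{0\le j<J}\exp\Bigl(\frac C{\theta_j}+C(J-j)-\frac c{\theta_{j+1}}\log\frac1{\theta_{j+1}}\Bigr).
\]
Here $J-j=\log(\theta/\theta_j)$ and $\theta_{j+1}=e\theta_j\le\theta$. For small $\theta$ each term is at most $e^{-1/\theta_j}$, so the sum is $O(1)$. \qed

\section{First Mollified Moment}\label{sec:first}

\subsection{Approximate Functional Equation}
Let $G(u)=e^{u^2}$ if $\tau=0$, and let $G(u)=e^{u^2}(1+m^2u^2/\tau^2)$ otherwise. Put
\[
K(u)=G(u)\frac{g(1/2+u)}{g(1/2)} .
\]
By \eqref{LRS}, the function $K$ is holomorphic for $\re u>-1/10$, and
\begin{equation}\label{Kbound}
\begin{aligned}
K(u)&\ll Q^Ce^{-(\im u)^2/2}&&(-1/40\le\re u\le1),\\
K'(u)/K(u)&\ll\log Q&&(|u|\le c).
\end{aligned}
\end{equation}
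Moving the contour in $\frac1{2\pi i}\int_{(1)}\Lambda_d(1/2+u)G(u)\,du/u$ to $\re u=-1$ and applying \eqref{FE}, we obtain for $d\in\sD$ that
\begin{equation}\label{AFE}
L_d(1/2)=U_d+\epsilon_1d^{i\tau}\,\overline{U_d},\qquad
U_d=\frac1{2\pi i}\int_{(1)}L_d(1/2+u)\,d^{mu/2}K(u)\frac{du}u,
\end{equation}
where $\epsilon_1=\epsilon_0\overline{g(1/2)}/g(1/2)$ has absolute value $1$. If $\Pi$ is self-dual and $(Q,\psi,a)$ is admissible, then $g(1/2)$ and $U_d$ are real, and $L_d(1/2)=2U_d$.

The next result evaluates the dyadic pieces of $U_d$.

\begin{prop}\label{prop:dyadic}
Let $V$ and $W$ be smooth, with supports in $[1/2,2]$ and $[1/2,1]$ respectively. For $Y\ge1$ and $(l,Q)=1$,
\begin{multline*}
\av{\sum_n\frac{\lambda(n)\chi_d(nl)}{\sqrt n}V\Bigl(\frac nY\Bigr)}_W
=\widehat W(0)\sum_n\frac{\lambda(n)\,\E\,\X(nl)}{\sqrt n}V\Bigl(\frac nY\Bigr)\\
+O\bigl(\|V\|_*\|W\|_*\,Q^2l\,(QlXY)^\eps\,Y^{1/4}X^{-1/2}\bigr).
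\end{multline*}
\end{prop}

The proof occupies the rest of this subsection and the next three. We may assume that $\|V\|_*=\|W\|_*=1$. Put $B=X^{1/2}Y^{-1/4}$. We multiply the left side by $\varrho X$ and insert $\mu^2(d)=\sum_{b^2\mid d}\mu(b)$, reading $\chi_d(nl)$ as a Jacobi symbol. Let $S_3$ be the contribution of $b>B$.

For $b\le B$ we write $d=b^2d'$ and $k=nl$. We may suppose that $(b,Qk)=1$, and then $d'\equiv a_b\bmod Q$, where $a_b=a\bar b^2$. Poisson summation modulo $Qk$ and the Chinese remainder theorem give
\begin{equation}\label{poisson}
\sum_{d'\equiv a_b\bmod Q}\leg{d'}kW\Bigl(\frac{b^2d'}X\Bigr)
=\frac X{b^2Qk}\sum_{h\in\mathbb Z}\phi_h(k)\,G_h(k)\,\widehat W\Bigl(\frac{hX}{b^2Qk}\Bigr),
\end{equation}
where
\[
\phi_h(k)=\iota_k\leg Qk e\Bigl(\frac{ha_b\bar k}Q\Bigr),\qquad k\bar k\equiv1\bmod Q .
\]
Let $S_1$ be the total contribution of $h=0$, and $S_2$ that of $h\ne0$.

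\subsection{The Main Term $S_1$}
By Lemma \ref{lem:gauss}, $\phi_0(k)G_0(k)$ is $\varphi(k)$ if $k$ is a square, and is $0$ otherwise. Hence
\[
S_1=\frac XQ\widehat W(0)\sum_{nl=\square}\frac{\lambda(n)}{\sqrt n}V\Bigl(\frac nY\Bigr)\frac{\varphi(nl)}{nl}
\sum_{\substack{b\le B\\(b,Qnl)=1}}\frac{\mu(b)}{b^2}.
\]
Completing the sum over $b$ gives $\varrho X$ times the main term of the proposition. By \eqref{LRS} and \eqref{mertens2},
\[
\sum_{nl=\square}\frac{|\lambda(n)|}{n^{1/2+\eps}}\ll l^\eps\prod_p\Bigl(1+\frac{CA_p^2}{p^{1+2\eps}}\Bigr)\ll l^\eps,
\]
so the completion costs $O((lY)^\eps X/B)$.

\subsection{Estimate of $S_2$}
Since $8\mid Q$, the function $\phi_h(k)$ depends only on $k$ modulo $Q$. It is therefore a linear combination of the characters $\xi$ modulo $Q$, with coefficients of absolute value at most $1$. Fix $b$, $\xi$ and $h\neq0$, and let $h_2^2$ be the largest square dividing $h$. We claim that
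\[
\Delta(s)=\sum_{(n,b)=1}\frac{\lambda(n)\xi(n)G_h(nl)}{n^{1/2+s}}
\]
continues holomorphically to $\re s\ge1/2+\eps$, and that in this region
\begin{equation}\label{Delta}
\Delta(s)\ll l\,h_2^{4/5}\bigl(Qbl|h|(1+|s|)\bigr)^\eps .
\end{equation}

By Lemma \ref{lem:gauss}, $\Delta(s)$ is an Euler product over $p\nmid bQ$. If also $p\nmid hl$, its factor is $1+\lambda(p)\xi(p)(\frac hp)p^{-s}$. This equals the factor of the series \eqref{lindelof}, for a character modulo $Qbl|h|$, multiplied by $1+O(A_p^2p^{-1-2\eps})$. So these primes are accounted for by \eqref{mertens2} and \eqref{lindelof}.

Now let $p\mid hl$, with $p^\nu\,\|\,h$ and $p^v\,\|\,l$. The term $n=p^j$ of the Euler factor has absolute value at most
\[
(j+1)^2p^{v-j\eps}\cdot p^{2j/5}\,\frac{|G_h(p^{j+v})|}{p^{j+v}} .
\]
By Lemma \ref{lem:gauss}, the last quotient can be non-zero in only three cases. It is at most $1$ if $j+v\le2\lfloor\nu/2\rfloor$. It is $p^{-1/2}$ if $j+v=\nu+1$ is odd, and it is $p^{-1}$ if $j+v=\nu+1$ is even. In each case its product with $p^{2j/5}$ is at most $p^{(4/5)\lfloor\nu/2\rfloor}$. The Euler factor is thus $O(p^{v+(4/5)\lfloor\nu/2\rfloor})$, and \eqref{Delta} follows.

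Put $H=b^2QlY/X$. The function $x\mapsto x^{-1}V(x)\widehat W(h/(Hx))$ and its first two derivatives are $O((1+|h|/H)^{-3})$. Mellin inversion and \eqref{Delta} give
\begin{multline*}
\sum_{(n,b)=1}\frac{\lambda(n)\xi(n)G_h(nl)}{n^{3/2}}V\Bigl(\frac nY\Bigr)\widehat W\Bigl(\frac{hY}{Hn}\Bigr)\\
\ll Y^{-1/2}\,l\,h_2^{4/5}\,(Qbl|h|Y)^\eps\Bigl(1+\frac{|h|}H\Bigr)^{-3}.
\end{multline*}
We have $\sum_{0<|h|\le t}h_2^{4/5}\le2t\sum_kk^{-6/5}\ll t$ for all $t>0$. Summing over $h$, $\xi$ and $b$, and redefining $\eps$, we conclude from \eqref{poisson} that
\[
S_2\ll(QlXY)^\eps\sum_{b\le B}\frac X{b^2Ql}\cdot Q\cdot\frac{lH}{Y^{1/2}}
\ll(QlXY)^\eps\,Ql\,BY^{1/2}.
\]

\subsection{Estimate of $S_3$}
For every positive $d\equiv a\bmod Q$, square-free or not, the restriction of $n\mapsto(\frac dn)$ to $(n,Q)=1$ is a character modulo $Qd$. By Mellin inversion and \eqref{lindelof}, the sum over $n$ is $O((QXY)^\eps)$ for each $d\le X$. Therefore
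\[
S_3\ll(QXY)^\eps\sum_{b>B}\frac X{b^2}\ll(QXY)^\eps\frac XB .
\]
Since $X/B=BY^{1/2}=X^{1/2}Y^{1/4}$ and $\varrho\asymp1/Q$, Proposition \ref{prop:dyadic} follows. \qed

\subsection{The Twisted First Moment}
For $\re u\ge-1/40$, we have $A_p^4|p^{-2-4u}|\le A_p^2p^{-11/10}$. Both $\E L_p(u,\X(p))$ and $D_p(1+2u)$ are then equal to $1+\lambda(p^2)p^{-1-2u}+O(A_p^2p^{-11/10})$, and so
\begin{equation}\label{local}
\E L_p(u,\X(p))=D_p(1+2u)\bigl(1+O(A_p^2p^{-11/10})\bigr).
\end{equation}
Put
\[
\cL(u)=\prod_{p\le y}L_p(u,\X(p)),\qquad\cH(u)=\prod_{p>y}\E L_p(u,\X(p)).
\]
By \eqref{local} and Lemma \ref{lem:sym}, $\cH$ continues meromorphically to $\re u\ge-1/40$. Finally, let $\widetilde W(u)=\int W(x)x^{mu/2}\,dx$.

\begin{prop}\label{prop:twisted}
Let $F$ be a polynomial involving only primes $p\le y$, and let $W$ be smooth and supported in $[1/2,1]$, with $\|W\|_*\ll1$. Then
\begin{multline*}
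\av{U_dF(d)}_W=\frac1{2\pi i}\oint_{|u|=1/\log X}\E\bigl[F\cL(u)\bigr]\,\cH(u)\,X^{mu/2}K(u)\widetilde W(u)\frac{du}u\\
+O\bigl(Q^C\|F\|X^{-1/40}\bigr).
\end{multline*}
\end{prop}

\begin{proof}
By linearity we may take $F=\X(l)$. Fix a smooth $V$ supported in $[1/2,2]$ such that $\sum_YV(n/Y)=1$ for $n\ge1$, where $Y$ runs over $1,2,4,\dots$. With $V_u(x)=V(x)x^{-u}$, we have
\[
U_d=\sum_Y\frac1{2\pi i}\int_{(\sigma_Y)}\Bigl(\frac{X^{m/2}}Y\Bigr)^u\Bigl(\frac dX\Bigr)^{mu/2}
\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}V_u\Bigl(\frac nY\Bigr)K(u)\frac{du}u .
\]
We choose $\sigma_Y=1/100$ if $Y\le X^{m/2}$, and $\sigma_Y=1$ otherwise. Apply Proposition \ref{prop:dyadic} with the weights $V_u$ and $W(x)x^{mu/2}$, whose norms grow polynomially in $|u|$. By \eqref{Kbound}, the error terms add up to
\[
\ll Q^Cl^2\sum_Y\Bigl(\frac{X^{m/2}}Y\Bigr)^{\sigma_Y}Y^{1/4+\eps}X^{-1/2+\eps}\ll Q^Cl^2X^{m/8-1/2+3\eps}.
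\]
This is acceptable because $m\le3$.

The main terms add up to
\[
\frac1{2\pi i}\int_{(1)}\E\bigl[\X(l)\cL(u)\bigr]\cH(u)X^{mu/2}K(u)\widetilde W(u)\frac{du}u .
\]
By \eqref{mertens2} and \eqref{local}, the Euler product $\E[\X(l)\cL(u)]\cH(u)$ is $D(1+2u)$ times a function that is holomorphic and $O(l)$ for $\re u\ge-1/40$. If $\tau\ne0$, the possible pole of $D(1+2u)$ at $u=i\tau/m$ is cancelled by a zero of $G$. We may therefore move the contour to $\re u=-1/40$, crossing only the pole at $u=0$. By Lemma \ref{lem:sym} and \eqref{Kbound}, the new integral is $O(Q^ClX^{-m/80})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}
We evaluate the factors in Proposition \ref{prop:twisted} on the circle $|u|=1/\log X$. Let $r$ be as in Lemma \ref{lem:sym}.

\begin{lem}\label{lem:H}
There is a number $h_0$ with $|h_0|\asymp1$ such that
\[
\cH(u)=h_0(u\log y)^{-r}\bigl(1+O(\theta)\bigr)\qquad(|u|=1/\log X).
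\]
\end{lem}

\begin{proof}
Let $\Phi(u)=(u\log y)^r\cH(u)$. By \eqref{local},
\[
\Phi(u)=(u\log y)^rD(1+2u)\prod_{p\le y}D_p(1+2u)^{-1}\cdot\Phi_1(u),
\]
where $\Phi_1$ is holomorphic and uniformly $1+o(1)$ for $\re u\ge-1/40$, as $X\to\infty$. Thus $\Phi$ is holomorphic and non-zero for $|u|\le1/\log y$. In this disc, Lemma \ref{lem:sym} and \eqref{mertens} give
\[
\frac{\Phi'}{\Phi}(u)\ll\log Q+\sum_{p\le y}\frac{A_p^2\log p}p\ll\log y .
\]
At $u=1/\log y$ the product defining $\cH$ converges, and \eqref{mertens2} shows that $|\Phi(1/\log y)|\asymp1$. Hence $h_0=\Phi(0)$ satisfies $|h_0|\asymp1$, and $\Phi(u)=h_0(1+O(|u|\log y))$.
\end{proof}

\begin{lem}\label{lem:expect}
For $|u|=1/\log X$ we have $\E[M\cL(u)]=1+O(\theta)$. If $\Pi$ is not self-dual, then also $\E[\overline M\cL(u)]\ll\theta$.
\end{lem}

\begin{proof}
Since $\cL(u)=\prod_je^{P_j(u)}$, both expectations factor over $j$. We have $M_0=e^{-P_0}$. For $j\ge1$ and $k=\ell_j+1$, we have $|M_j-e^{-P_j}|\le|P_j|^ke^{|P_j|}/k!$. H\"older's inequality and Lemma \ref{lem:subgauss} then give
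\begin{equation}\label{truncation}
\E\bigl|(M_j-e^{-P_j})e^{P_j(u)}\bigr|\ll\frac{(Ck)^{k/2}}{k!}\ll\theta_j .
\end{equation}

By \eqref{bc},
\[
\frac{L_p(u,\X(p))}{L_p(0,\X(p))}=1+\bigl(b_p(u)-b_p(0)\bigr)\X(p)+O(e_p),\qquad
e_p=\frac{A_p^2\log p}{p\log X},
\]
and $\sum_{p\in\cI_j}e_p\ll\theta_j$ by \eqref{mertens}. As $\E\,\X(p)=0$, this and \eqref{truncation} show that $\E[M_je^{P_j(u)}]=1+O(\theta_j)$. The first claim follows because $\sum_j\theta_j\ll\theta$.

For the second claim, put
\[
\zeta_p=L_p(0,\X(p))\big/\,\overline{L_p(0,\X(p))},\qquad\kappa_p=\E\,\zeta_p .
\]
Then $|\zeta_p|=1$ and $\zeta_p=1+O(A_p/\sqrt p)$, so that $\E[\zeta_p\X(p)]\ll A_p/\sqrt p$. Multiplying the previous expansion by $\zeta_p$, we get
\[
\E\Bigl[L_p(u,\X(p))\big/\,\overline{L_p(0,\X(p))}\Bigr]=\kappa_p+O(e_p).
\]
Since $|\kappa_p|\le1$, it follows as before that
\[
\E[\overline M\cL(u)]=\prod_{p\le y}\kappa_p+O(\theta).
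\]
Let $z=X^{\theta^3}\ge Q$. For $p>z$ the number $t_p=\im b_p(0)$ is $o(1)$, and
\[
|\kappa_p|\le\frac{1+p\cos2t_p}{p+1}\le\exp(-t_p^2),\qquad
t_p^2=\frac{(\im\lambda(p))^2}p+O\Bigl(\frac{A_p^4}{p^2}\Bigr).
\]
The error terms are summable by \eqref{LRS} and \eqref{mertens2}. By Lemma \ref{lem:sym}(ii),
\[
\prod_{p\le y}|\kappa_p|\ll\Bigl(\frac{\log z}{\log y}\Bigr)^{1/2}=\theta .\qedhere
\]
\end{proof}

We apply Proposition \ref{prop:twisted} with $F=M$ and $W=W_0$. Its error term is $o(1)$ for small $\theta$, by \eqref{lengthM} and $Q\le X^{\theta^3}$. On the circle we have $X^{mu/2}\ll1$, and $K(u)\widetilde W_0(u)=1+O(\theta)$ by \eqref{Kbound}. Lemmas \ref{lem:H} and \ref{lem:expect} therefore give
\begin{equation}\label{mainterm}
\begin{split}
\av{U_dM(d)}&=\frac{h_0}{2\pi i}\oint_{|u|=1/\log X}\frac{X^{mu/2}}{(u\log y)^r}\bigl(1+O(\theta)\bigr)\frac{du}u+o(1)\\
&=h_0\,\theta^{-r}\bigl((m/2)^r+O(\theta)\bigr).
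\end{split}
\end{equation}
If $\Pi$ is self-dual, then $L_d(1/2)=2U_d$ and the theorem follows.

If $\Pi$ is not self-dual, then $r=0$. Put $W_1(x)=W_0(x)x^{-i\tau}$. Proposition \ref{prop:twisted} with $F=\overline M$ and $W=W_1$, together with the same two lemmas, gives
\[
\Bigl|\av{d^{i\tau}\,\overline{U_d}\,M(d)}\Bigr|=\Bigl|\av{U_d\,\overline M(d)}_{W_1}\Bigr|\ll\theta .
\]
By \eqref{AFE} and \eqref{mainterm}, $\av{L_d(1/2)M(d)}=h_0+O(\theta)$. As $|h_0|\gg1$ with a constant independent of $\theta$, the theorem follows for small $\theta$. \qed

\subsection{Proof of Theorem \ref{thm:uniform}}
Fix $\theta$ for which Theorems \ref{thm:upper} and \ref{thm:first} hold, and let $\delta=\theta^3$. By the Cauchy--Schwarz inequality,
\[
\av{\mathbf 1_{L_d(1/2)\ne0}}\ge\frac{|\av{L_d(1/2)M(d)}|^2}{\av{|L_d(1/2)M(d)|^2}}\gg_\pi1 .
\]
The Euler factors at $p\mid Q$ are finite and non-zero at $1/2$. Since $W_0$ is bounded and $\varrho\gg1/Q$, the theorem follows. \qed

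\subsection{Proof of Theorem \ref{thm:main}}
Let $n=2$, so that $\#\sF_2(X)\ll X$. By Theorem \ref{thm:uniform} it is enough to check that $(8N,1,1)$ is admissible. This is clear if $\pi$ is not self-dual. Otherwise $m=3$. The exterior square $L$-function of $\pi\otimes\chi_d$ is then entire, so its symmetric square $L$-function has a pole at $s=1$. By a theorem of Lapid \cite{Lap}, a cuspidal representation with this property has root number $+1$.

Now let $n\ge4$, and allow implied constants to depend on $n$. Let $k$ be the number of divisors of $n$. Since $(n,p-1)=\sum_{f\mid(n,p-1)}\varphi(f)$, Mertens' theorem for arithmetic progressions gives
\begin{equation}\label{meanorder}
\sum_{p\le x}\frac{(n,p-1)}p=k\log\log x+O(1),
\end{equation}
where here and below all primes are included. The number of primitive characters of a given conductor with $\chi^n=1$ is a multiplicative function of the conductor. It is at most $2n$ at prime powers and equals $(n,p-1)-1$ at a prime $p$. By \eqref{meanorder} and the standard upper bound for non-negative multiplicative functions \cite[Theorem 2.14]{MV},
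\begin{equation}\label{familysize}
\#\sF_n(X)\ll X(\log X)^{k-2}.
\end{equation}

Fix a prime $p_0\equiv1\bmod n$ not dividing $N$, and a character $\psi_0$ modulo $p_0$ of order $n$. For square-free $f$ coprime to $2Np_0$, consider the characters
\[
\psi=\psi_0\prod_{p\mid f}\psi_p,\qquad\psi_p\bmod p,\quad\psi_p^n=1,\quad\psi_p^2\ne1 .
\]
They have conductor $p_0f$, and there are $\nu(f)=\prod_{p\mid f}((n,p-1)-2)$ of them. The representation $\pi\otimes\psi$ is not self-dual, because $\pi$ is unramified at $p_0$ and $\psi_0^2\neq1$. Thus, with $Q=8Np_0f$, each of the $\varphi(Q)/2$ reduced classes $a\equiv1\bmod4$ gives an admissible triple.

Let $f\le X^{\delta/3}$. For large $X$ we have $Q\le(X/(p_0f))^\delta$, so Theorem \ref{thm:uniform} applies with $X/(p_0f)$ in place of $X$. Summing over $a$, we find for each $\psi$ that there are $\gg X\varphi(f)/f^2$ square-free integers $d\le X/(p_0f)$ with
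\[
d\equiv1\bmod4,\qquad(d,Q)=1,\qquad L(1/2,\pi\otimes\psi\chi_d)\ne0 .
\]
Each character $\chi=\psi\chi_d$ is primitive, has order $n$ and has conductor at most $X$. It determines the pair $(\psi,d)$, since $\chi_d$ is the product of the local components of $\chi$ of order two. Hence the number of $\chi\in\sF_n(X)$ with $L(1/2,\pi\otimes\chi)\ne0$ is
\[
\gg X\sum_{\substack{f\le X^{\delta/3}\\(f,2Np_0)=1}}\frac{\mu^2(f)\nu(f)\varphi(f)}{f^2}.
\]

To bound this sum from below, let $\eta>0$ and sum the same terms over all $f$ coprime to $2Np_0$ whose prime factors are at most $X^\eta$. By \eqref{meanorder}, the total is $\asymp(\eta\log X)^{k-2}$. The mean of $\log f$ with respect to these weights is at most $\sum_{p\le X^\eta}n(\log p)/p\ll\eta\log X$. So for a small fixed $\eta$, at least half of the total comes from $f\le X^{\delta/3}$. The number of non-vanishing twists is therefore $\gg X(\log X)^{k-2}$, and comparison with \eqref{familysize} completes the proof. \qed

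\end{document}
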